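\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathscr B}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cH}{\mathscr H}
\newcommand{\cI}{\mathscr I}
\newcommand{\cK}{\mathscr K}
\newcommand{\cO}{\mathscr O}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cV}{\mathscr V}
\newcommand{\gm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

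\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Finiteness of modular bundles on hyperk\"ahler fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a slope-stable modular vector bundle of rank $r$ on a hyperk\"ahler manifold $X$ of Type $K3^{[2]}$ has discriminant $k\,c_2(X)$ with $0\le k\le 3r^{14}$. Hence, in each rank and up to twist, such bundles form finitely many families. This is the opposite of what happens on $K3$ surfaces. The proof rests on a Grauert--M\"ulich theorem for the rulings of exceptional divisors, and on a local homogeneity theorem obtained by deforming to fourfolds with large automorphism groups.
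\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A polarized $K3$ surface carries slope-stable vector bundles of every rank $r\ge2$ with arbitrarily large discriminant. Thus a single rank already yields infinitely many moduli spaces, of unbounded dimension.

O'Grady~\cite{OG1} introduced modular sheaves in order to carry the theory over to hyperk\"ahler (HK) manifolds of higher dimension, and much of it does carry over. Stability is governed by a chamber decomposition, and there are existence and uniqueness theorems for rigid bundles~\cite{OG1}. There is a substitute for the Mukai vector, due to Markman~\cite{Ma2} and Beckmann~\cite{Be}. Bundles on fourfolds of Type $K3^{[2]}$ have moduli spaces giving HK manifolds of Type OG10 (Bottini~\cite{Bo}) and of Type $K3^{[a^2+1]}$ for every $a$ (O'Grady~\cite{OG2}). See~\cite{OG3} for a survey.

The first of the basic open questions listed in~\cite[\S1.2]{OG2} asks which characteristic classes are realized by slope-stable bundles. We show that on fourfolds of Type $K3^{[2]}$ the answer differs in kind from the answer on surfaces: in each rank only finitely many discriminants of modular bundles occur. In particular it is no accident that in~\cite{OG2} the rank, which is $8a^3$, grows with the dimension of the moduli space.

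\subsection{Modular bundles}
The discriminant of a vector bundle $\cE$ of rank $r$ is
\[
\Delta(\cE)=2rc_2(\cE)-(r-1)c_1(\cE)^2=c_2(End(\cE)).
\]
Let $X$ be a HK fourfold with Beauville--Bogomolov--Fujiki form $q$. Following~\cite{OG1}, $\cE$ is called \emph{modular} if the quadratic form $\alpha\mapsto\int_X\Delta(\cE)\alpha^2$ is a multiple of $q$. In Type $K3^{[2]}$ we have $H^4(X;\QQ)=\Sym^2H^2(X;\QQ)$, so this means that $\Delta(\cE)$ is a rational multiple of $c_2(X)$.

\subsection{Main results}
\begin{thm}\label{main}
Let $X$ be a HK manifold of Type $K3^{[2]}$. Let $\cE$ be a modular vector bundle of rank $r$ on $X$ which is slope-stable for some K\"ahler class. Then
\[
\Delta(\cE)=k\,c_2(X),\qquad 0\le k\le 3r^{14}.
\]
\end{thm}
The lower bound is Bogomolov's inequality. The content of the theorem is the upper bound, which depends neither on $X$ nor on the K\"ahler class.

\begin{crl}\label{finite}
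Fix a positive integer $r$, and let $X$ be of Type $K3^{[2]}$.
\begin{enumerate}
\item If $h$ is a polarization of $X$, the $h$ slope-stable modular vector bundles of rank $r$ form a bounded family up to tensorization by line bundles.
\item If $X$ is very general, the moduli space of \emph{all} slope-stable vector bundles of rank $r$ on $X$ has finitely many irreducible components.
\end{enumerate}
\end{crl}

\begin{rmk}
We do not expect the exponent $14$ to be optimal. It cannot be lowered below $8/3$: the bundle $\Sym^j\Theta_X$ is slope-stable and modular, with $r=\binom{j+3}{3}$ and $k=2r\binom{j+4}{5}$. We make no claim about other deformation types, or about sheaves which are not locally free.
\end{rmk}

\subsection{Outline of the paper}
A Lagrangian plane $P\subset X$ has $\int_Pc_2(X)=-3$. Therefore a modular bundle with large discriminant is very unstable on $P$, and it suffices to bound its splitting type on one line of $P$. By Verbitsky's theory we may move the bundle to a fourfold of our choice. We choose one where $P$ meets two ruled divisors, and where a fiber of the first ruling breaks into a line of $P$ and a fiber of the second ruling.

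Section~\ref{sec:def} collects facts on deformations and on the two divisors. In Section~\ref{sec:special} we produce a dense set of fourfolds with a large automorphism group acting on the moduli spaces of modular bundles. This uses O'Grady's chamber theorem and Verbitsky's density theorem.

In Section~\ref{sec:hom} we deduce that a very general bundle is $\SL_2$-equivariant near certain contractible subvarieties. The argument is an algebro-geometric analogue of Furstenberg's lemma and of the algebraic hull of a cocycle (see~\cite{Zi}), with a holomorphic volume form in place of a finite invariant measure.

Section~\ref{sec:GM} contains the Grauert--M\"ulich theorem. A large gap in the splitting type on a ruling would obstruct the twistor deformation of the bundle. The difficulty is that this obstruction lives in $H^2(\cO)$ of a $K3$ surface, so it is lost if a single point is removed. Hence isolated jumping fibers must be controlled. We use local homogeneity for those which move, and a theorem of Cantat and Dujardin for those which do not.

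Section~\ref{sec:proof} concludes the proof. The appendix contains two local results on equivariant bundles.

\subsection{Conventions}
\begin{itemize}
\item ``Fourfold'' means HK manifold of Type $K3^{[2]}$, and ``stable'' means slope-stable. Moduli spaces and bases of Kuranishi families are given the reduced structure.
\item A point of an irreducible complex space is \emph{very general} if it lies outside a suitable countable union of nowhere dense, locally closed, real analytic subsets.
\item The \emph{splitting type} of $\bigoplus\cO_{\PP^1}(e_i)$ is $e_1\ge\dots\ge e_r$. Its \emph{gaps} are the numbers $e_s-e_{s+1}$. It is \emph{$b$-bounded} if all $|e_i|\le b$, which is an open condition in families.
\item For an irreducible variety $Z$, we let $p_g(Z)$ be the geometric genus of a smooth projective model. A point has $p_g=1$.
\item An action of an algebraic group on a formal completion is a compatible system of algebraic actions on the infinitesimal neighborhoods. $\PP(\Theta)$ is the bundle of tangent lines.
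\end{itemize}

\section{Deformations of modular bundles}\label{sec:def}

\subsection{Admissible bundles}
From now until Subsection~\ref{sub:end} we fix $r\ge2$ and $k\in\QQ$.
\begin{dfn}
A vector bundle $\cF$ on a fourfold $X$ is \emph{admissible} if it has rank $r$, $c_1(\cF)=0$, $c_2(\cF)=k\,c_2(X)$, and it is stable for some K\"ahler class. We let $M(X,\omega)$ be the moduli space of $\omega$-stable admissible bundles.
\end{dfn}
Stability is open in $(X,\omega,\cF)$, so small deformations of admissible bundles are admissible. Slopes are proportional to $q(c_1,\omega)$. Hence stability depends only on the orthogonal projection of $\omega$ to $\NS(X)_\RR$, when $\NS(X)$ is non degenerate.

We use the following results of Verbitsky~\cite{V1,V2}. A polystable bundle whose $c_1$ and $c_2$ are invariant under the $\mathrm{SU}(2)$ attached to $\omega$ is hyperholomorphic. In particular every $\cF\in M(X,\omega)$ extends over the twistor family $(X_t,\omega_t)$. This identifies the spaces $M(X_t,\omega_t)$ as real analytic spaces and matches their irreducible components. Their smooth loci are hyperk\"ahler, the holomorphic symplectic form being Mukai's form.

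\begin{prp}\label{verb}
\begin{enumerate}
\item If $\omega,\omega'$ are very general K\"ahler classes on fourfolds $X,X'$, the irreducible components of $M(X,\omega)$ and $M(X',\omega')$ are in bijection, and they are finite in number.
\item If $\cF$ is admissible, the map $\Def(X,\cF)\to\Def(X)$ is open.
\item If $H$ is ample, every irreducible component $M$ of $M(X,H)$ has $p_g(M)>0$.
\end{enumerate}
\end{prp}
\begin{proof}
(1) The twistor lines of $\omega$ and $\omega'$ are joined by a chain of twistor lines meeting at fourfolds with trivial Picard group, see~\cite{Hu}. On such fourfolds stability does not depend on the K\"ahler class. Finiteness follows from Maruyama's boundedness theorem~\cite{Mar}, taking $X'$ projective of Picard number one.

(2) Let $\cF$ be $\omega$-stable, and let $d$ be the dimension of $M(X,\omega)$ at $\cF$. Choose $d$ functions giving a finite map from a small neighborhood of $\cF$ in $\Def(X,\cF)$ to $U\times W$, where $U\subset\Def(X)$ and $W\subset\CC^d$ are polydiscs. The set $U'$ of $t\in U$ such that $\{t\}\times W$ lies in the image is analytic. Twistor deformation preserves local dimensions of moduli spaces, so $U'$ contains the germ of the twistor line of every K\"ahler class near $\omega$. The tangent directions of these lines are Zariski dense in $H^1(\Theta_X)\cong H^{1,1}(X)$. Hence $U'=U$.

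(3) Extend a quasi-universal family, defined over a dense open subset of $M$, to a coherent sheaf on the product of $X$ with a smooth projective model of $M$. Its $\mathrm{ch}_2$ defines a regular extension of Mukai's form. The top power of this form is non zero.
\end{proof}

\subsection{Exceptional divisors}\label{sub:exc}
Let $\Lambda=\Lambda_{K3}\oplus\ZZ\delta$, with $q(\delta)=-2$, be the $K3^{[2]}$ lattice. Fix $\gamma\in\Lambda_{K3}$ with $q(\gamma)=-2$. Throughout, $N$ is one of
\[
\la\delta\ra,\qquad \la\gamma\ra,\qquad \la\delta,\gamma\ra .
\]
An \emph{$N$-fourfold} is a marked fourfold, in a fixed component of the marked moduli space, on which the listed generators of $N$ are of type $(1,1)$ and pair positively with K\"ahler classes. The locus $\Def(X,N)\subset\Def(X)$ where $N$ remains of type $(1,1)$ is an open subset of the period domain $\Omega_N$ of $N^\perp$. We let $\Def(X,\cF,N)$ be its preimage in $\Def(X,\cF)$. By Proposition~\ref{verb}(2), every irreducible component of $\Def(X,\cF,N)$ dominates $\Def(X,N)$.

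Let $\Mon_N$ be the group of monodromy operators fixing $N$ pointwise. It has finite index in $\mathrm O(N^\perp)$. We use the Torelli theorem (see~\cite{Ma1}) and the following two facts.
\begin{itemize}
\item \emph{K\"ahler cone}~\cite{BHT,Mo}. It is a component of the complement, in the positive cone, of the hyperplanes orthogonal to the classes in $\NS(X)$ of square $-2$, or of square $-10$ and divisibility $2$.
\item \emph{Density}~\cite{V3}. For a lattice of signature $(3,n)$ with $n\ge3$, a positive $2$-plane containing no non zero rational vector has dense orbit in the period domain under every finite index subgroup of the orthogonal group.
\end{itemize}
In particular, if $N$ has rank one then a very general $N$-fourfold is determined by its period.

If $C$ is a smooth rational curve on a $K3$ surface $S$, we let $X(S,C)$ be the Mukai flop of $S^{[2]}$ along the plane $C^{(2)}$. We mark it so that $\gamma=[C]$, and $2\delta$ is the class of the divisor of non reduced subschemes.

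\begin{prp}\label{struct}
Let $X$ be a very general $N$-fourfold.
\begin{enumerate}
\item If $N$ has rank one, $X$ contains a smooth divisor $D$ of class $2\delta$ or $\gamma$, with a $\PP^1$-bundle structure $p\colon D\to B$ over a $K3$ surface. This structure deforms over $\Def(X,N)$. Restriction identifies the Hodge structures $N^\perp_\QQ$ and $H^2(B;\QQ)$, and their forms up to a scalar. If $N=\la\delta\ra$ then $X=B^{[2]}$ and $D=\PP(\Theta_B)$.
\item If $N=\la\delta,\gamma\ra$ then $X$ is $S^{[2]}$ or $X(S,C)$, where $\Pic(S)=\ZZ[C]$.
\end{enumerate}
\end{prp}
\begin{proof}
(1) The case of $\delta$ is standard. For $\gamma$, projective examples are given in~\cite{vGK}. The map $H^2(\cO_X)\to H^2(\cO_D)$ is bijective, so by duality $D$ is semiregular. Thus $D$ deforms over $\Def(X,N)$, and it remains a $\PP^1$-bundle. The assertion on $H^2(B)$ follows from $\int_X\alpha^2D^2=q(\alpha)q(D)$ for $\alpha\in N^\perp$. By density and Torelli, a very general $N$-fourfold is isomorphic to a small deformation of one of these examples.

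(2) The only wall is $(2\gamma-\delta)^\perp$, so there are two $N$-fourfolds with a given very general period. One is $S^{[2]}$. Lemma~\ref{kummer} below gives a projective $X(S_0,C_0)$ on the other side of that wall. Its small deformations as an $N$-fourfold are of the form $X(S,C)$, and we conclude as before.
\end{proof}
In case (1) we write $\ell_y=p^{-1}(y)$. We have $D\cdot\ell_y=-2$, and $\Pic(B)=0$ if $X$ is very general. Moreover
\begin{equation}\label{Kcube}
K_D^3=3q(D)^2=\begin{cases}192&\text{if }N=\la\delta\ra,\\ 12&\text{if }N=\la\gamma\ra.\end{cases}
\end{equation}

\subsection{Multisections}
A \emph{multisection} of a $\PP^1$-bundle is a prime analytic divisor dominating the base.

\begin{lmm}\label{multi}
\begin{enumerate}
\item Let $p\colon D\to B$ be as in Proposition~\ref{struct}(1), or a small deformation of it. Let $\Gamma$ be a group acting on $D\to B$, such that no finite index subgroup fixes a non zero element of $\Pic(B)$. Then no multisection is invariant under a finite index subgroup of $\Gamma$. In particular, if $\Pic(B)=0$ there are no multisections over the complement of a finite set.
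\item If $\Pic(S)=\ZZ[C]$, then $\PP(\Theta_S)$ has no multisections over the complement of $C$ and a finite set.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) Let $\Sigma$ be an invariant multisection. Its branch locus contains no curves and $B$ is simply connected, so $\Sigma\to B$ is bimeromorphic. The class $2\Sigma+K_D$ is invariant and comes from $B$, hence it is zero. If $N=\la\gamma\ra$ this contradicts~\eqref{Kcube}, because $8\nmid12$. If $N=\la\delta\ra$ it says that the invertible subsheaf of $\Theta_B$ defined by $\Sigma$ is trivial, whereas $H^0(\Theta_B)=0$. For the last sentence, multisections extend across finitely many fibers by Remmert--Stein.

(2) Let $\overline S$ be the orbifold obtained by contracting $C$. By Remmert--Stein on orbifold charts, a multisection extends over $\overline S$. Since $\overline S$ contains no curves, the multisection defines a finite cover of $\overline S$ which is \'etale in codimension one, say of degree $d$. This cover is a $K3$ orbifold or a torus, and its orbifold Euler number is $d(24-\frac32)$. Hence $d=1$. We get an invertible subsheaf of $\Theta_S$, which is trivial away from $C$. A vector field on $S\setminus C$ extends to $\overline S$ and lifts to $S$, so this is impossible.
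\end{proof}

\begin{lmm}\label{wronski}
Let $p\colon D^\circ\to B^\circ$ be a $\PP^1$-bundle without multisections over a connected manifold. Let $\cH$ be a vector bundle of rank $\rho$ on $D^\circ$. Suppose that its splitting type is the same on all fibers, with all $e_i\le-\rho-2$. Then $H^1(D^\circ,\cH)=H^0(B^\circ,R^1p_*\cH)=0$.
\end{lmm}
\begin{proof}
Using the relative Harder--Narasimhan filtration we may assume that all the $e_i$ equal $-c$, with $c\ge\rho+2$. A non zero section of $R^1p_*\cH$ determines, for general $y$, a non zero subspace of dimension at most $\rho$ of
\[
H^1(\PP^1,\cO(-c))\cong H^0(\PP^1,\cO(c-2)),
\]
the isomorphism being $\SL_2$-equivariant. This linear series is not complete, so its Wronskian has zeros. They sweep out a multisection.
\end{proof}

\section{Fourfolds with many automorphisms}\label{sec:special}

\subsection{Main result}
\begin{prp}\label{special}
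Let $X$ be a very general $N$-fourfold and let $\cF$ be admissible on $X$. After shrinking $\Def(X,\cF,N)$, there is a dense set of $t\in\Def(X,N)$ for which $X_t$ has a polarization $H$ and a group $\Gamma$ of symplectic automorphisms with the following properties.
\begin{enumerate}
\item $\Gamma$ fixes $N$ pointwise, and no finite index subgroup of $\Gamma$ fixes a non zero class in $\NS(X_t)\cap N^\perp$.
\item The bundles on $X_t$ parametrized by $\Def(X,\cF,N)$ are $H$-stable, and pull-back by $\Gamma$ preserves $M(X_t,H)$.
\item If $X=X(S,C)$ then $X_t\cong X(S_0,C_0)$, where $\Gamma$ acts through automorphisms of the pair $(S_0,C_0)$ and has Zariski dense image in $\Aut(C_0)$.
\end{enumerate}
\end{prp}
We call such a triple $(X_t,H,\Gamma)$ \emph{special}. We will freely replace $\Gamma$ by finite index subgroups. In particular we may assume that it preserves each component of $M(X_t,H)$.

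\subsection{Preliminary results}
We recall O'Grady's chamber theorem~\cite[Prop.~3.4]{OG1}. There is a number $a$, depending only on $r$ and $k$, with the following property. Two ample classes define the same stable admissible bundles if they lie in the same component of the complement of the \emph{walls} $\lambda^\perp$, where $\lambda\in\NS(X)$ and $-a\le q(\lambda)<0$. We take $a\ge10$, so that the walls of the K\"ahler cone are among these.

\begin{lmm}\label{nowall}
Let $L\subset N^\perp$ be a primitive sublattice of signature $(1,2)$ with $|q(x)|>4a$ for all non zero $x\in L$. Suppose that $\NS(X)_\QQ=N_\QQ\oplus L_\QQ$. If $\eta\in N_\RR$ and $h\in L_\RR$ satisfy $q(h)>2|q(\eta)|$, then $h-\eta$ lies on no wall $\lambda^\perp$ with $\lambda\notin N$.
\end{lmm}
\begin{proof}
Write $\lambda=\lambda_N+\lambda_L$. Then $2\lambda_L\in L$ is non zero, so $|q(\lambda_L)|>a$. Since $q(\lambda)\ge-a$ we get $q(\lambda_L)>a$ and $|q(\lambda_N)|<2q(\lambda_L)$. Hence
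\[
q(\lambda_N,\eta)^2\le 2q(\lambda_L)|q(\eta)|<q(\lambda_L)q(h)\le q(\lambda_L,h)^2. \qedhere
\]
\end{proof}

\begin{lmm}\label{kummer}
There are a $K3$ surface $S_0$, a smooth rational curve $C_0\subset S_0$, a lattice $L\subset[C_0]^\perp$ as in Lemma~\ref{nowall}, and a group $\Gamma_0\subset\Aut(S_0,C_0)$ such that:
\begin{enumerate}
\item $\NS(S_0)_\QQ=\QQ[C_0]\oplus L_\QQ$, and the period plane of $S_0$ contains no non zero rational vector;
\item $\Gamma_0$ acts trivially on $L^\perp$, and has Zariski dense image in $\mathrm{SO}(L_\CC)$ and in $\Aut(C_0)$;
\item $X(S_0,C_0)$ is projective, and $h-x\delta-y\gamma$ is ample on it if $0<2y<x$ and $h\in L_\RR$ lies in the positive cone with $q(h)>4(x^2+y^2)$.
\end{enumerate}
\end{lmm}
\begin{proof}
The lattice $L_1=\la6\ra\oplus\la-2\ra\oplus\la-2\ra$ does not represent zero. Fix an integer $n>a$. By surjectivity of the period map there is an abelian surface $A$ with $\NS(A)\cong L_1(n)$. Since $\rho(A)=3$, the ring $\End(A)$ is an order in an indefinite quaternion algebra. Let $\Gamma_0$ be the group of its units of norm one acting trivially on $A[2]$. It is finitely generated, and Zariski dense in $\SL(T_0A)$.

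Let $C_0$ be one of the sixteen exceptional curves of the Kummer surface of $A$, and let $L\cong L_1(2n)$ be the image of $\NS(A)$. Then (2) holds on the Kummer surface. Since $\Gamma_0$ acts trivially on $L^\perp$, its action extends to the small deformations on which $L$ and $[C_0]$ remain algebraic. Let $S_0$ be a very general one. Then (1) and (2) hold.

The surface $S_0$ has K\"ahler classes close to a positive class in $L$. By Lemma~\ref{nowall}, the classes in (3) with $0<x<2y$ instead of $0<2y<x$ are ample on $S_0^{[2]}$. Crossing the wall $x=2y$ flops finitely many planes on which $h$ is trivial~\cite{WW}. The only such plane is $C_0^{(2)}$. This gives (3).
\end{proof}

\subsection{Proof of Proposition~\ref{special}}
Let $\cF$ be stable for the K\"ahler class $\omega=\omega_0-\eta$, with $\omega_0\perp N$ and $\eta\in N_\QQ$. We may assume that $\eta$ lies on no wall $\lambda^\perp$ with $\lambda\in N$. Since $\NS(X)=N$ we may rescale $\omega_0$ so that $q(\omega_0)>2|q(\eta)|$. For $t$ near the base point, choose a K\"ahler class $\omega_t$ near $\omega$ with $N$-component $-\eta$. The nearby deformations of $\cF$ are $\omega_t$-stable.

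Take a very general period orthogonal to $N+L$. If $N$ has rank two take that of $S_0^{[2]}$. Its $\Mon_N$-orbit is dense. Let $t$ belong to this orbit, and change the marking so that $\NS(X_t)_\QQ=N_\QQ\oplus L_\QQ$. Consider the convex set
\[
\{h-\eta\mid h\in L_\RR\text{ in the positive cone},\ q(h)>2|q(\eta)|\}.
\]
It contains the projection of $\omega_t$ to $\NS(X_t)_\RR$, and it meets no wall by Lemma~\ref{nowall}. Hence it consists of ample classes, and its rational points all define the same moduli space. Let $H$ be such a point. By openness of stability, $\omega_t$-stable admissible bundles are $H$-stable.

The group $\Gamma_0$ acts on $\Lambda$ by monodromy operators. They fix the period of $X_t$ and preserve the convex set. By Torelli they are induced by automorphisms. This proves (1) and (2). Item (3) follows from Lemma~\ref{kummer}(3) and Torelli. \qed

\section{Local homogeneity}\label{sec:hom}

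\subsection{Main result}\label{sub:hom}
We first describe the divisor of class $2\delta$ on $X(S,C)$. In $S^{[2]}$ the divisor $\PP(\Theta_S)$ meets $C^{(2)}$ in the smooth conic $K=\PP(\Theta_C)$. Let $T$ be the blow up of $\PP(\Theta_S)$ along $K$. It is the strict transform of $\PP(\Theta_S)$ in the blow up of $S^{[2]}$ along $C^{(2)}$, so we have maps
\[
S\longleftarrow T\overset{\nu}{\longrightarrow}X(S,C).
\]
For $y\notin C$ we let $\ell_y$ be the fiber of $T$ over $y$. The fiber over $c\in C$ is $m_c\cup n_c$, where $n_c$ is the exceptional curve. The map $\nu$ sends $n_c$ isomorphically onto a line in the flopped plane $P\subset X(S,C)$. We let $\widehat S$ be the completion of $S$ along $C$, and we put $R=\CC[[y_1,y_2]]$.

\begin{prp}\label{hom}
Let $(X,H,\Gamma)$ be special, and let $M$ be an irreducible component of $M(X,H)$.
\begin{enumerate}
\item Suppose that $N$ has rank one. Let $Z\subset M\times B$ be a $\Gamma$-invariant irreducible subvariety which dominates both factors and is generically finite over $M$. Let $(\cF,y)\in Z$ be very general, and let $\cV$ be the restriction of $\cF$ to the completion of $D$ along $\ell_y$. Then this completion may be identified with $\PP^1_R$ in such a way that $\cV$ is $\SL_2$-equivariant. Here $\SL_2$ acts in the standard way on $\PP^1$, and:
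\begin{enumerate}
\item if $N=\la\gamma\ra$, it acts trivially on $R$;
\item if $N=\la\delta\ra$, it acts in the standard way on $(y_1,y_2)$, and $\PP^1_R$ is the projectivized tangent bundle of the formal plane. Moreover $\varphi^*\cV\cong\cV$ for some area preserving automorphism $\varphi$ of the formal plane with identity linear part and non zero quadratic part.
\end{enumerate}
\item Suppose that $X=X(S,C)$, and let $\cF\in M$ be very general. Then $\widehat S$ may be identified with the completion of the minimal resolution of $\CC^2/\pm1$ along the exceptional curve, in such a way that the restriction of $\nu^*\cF$ to $T\times_S\widehat S$ is $\SL_2$-equivariant.
\end{enumerate}
\end{prp}

\subsection{Preliminary results}
To treat all cases together, in case (2) we let $B$ be a point and $Z=M$. In each case $p_g(Z)>0$, by Proposition~\ref{verb}(3). We define a principal $G$-bundle $\Pi\to B$ with an action of $\Gamma$.
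\begin{itemize}
\item In case (1a), $G=\SL_2\times\PGL_2$. A point of $\Pi$ over $y$ is a symplectic basis of $T_yB$ together with an isomorphism $\PP^1\cong\ell_y$.
\item In case (1b), $\Pi$ is the bundle of $2$-jets of symplectic charts of $B$. Its group is $G=\SL_2\ltimes\Sym^3\CC^2$.
\item In case (2), $\Pi=G=\Aut(C)$.
\end{itemize}
In each case $G$ is generated by one-parameter unipotent subgroups.

\begin{lmm}\label{hull}
No finite index subgroup of $\Gamma$ preserves a rational reduction of $\Pi$ to a proper closed subgroup $G'\subset G$.
\end{lmm}
\begin{proof}
In case (2) this is Proposition~\ref{special}(3). In case (1) no finite index subgroup preserves a curve in $B$, so an invariant reduction is regular outside a finite set. A proper closed subgroup of $\PGL_2$ has a finite orbit on $\PP^1$. By Lemma~\ref{multi}(1), whose proof applies both to $D$ and to $\PP(\Theta_B)$, the group $G'$ surjects onto $\SL_2$, and in case (1a) also onto $\PGL_2$.

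In case (1a), $G'$ is then the graph of a surjection $\SL_2\to\PGL_2$. Thus $D\cong\PP(\Theta_B)$ outside finitely many fibers, hence everywhere by Hartogs. This contradicts~\eqref{Kcube}.

In case (1b), $G'$ is a Levi subgroup because $\Sym^3\CC^2$ is irreducible. The reduction is then a connection on $\Theta_B$, and it is regular everywhere by Hartogs. This contradicts $c_2(B)=24$.
\end{proof}

\begin{lmm}\label{furst}
Let $G'\subset G$ be a proper closed subgroup. Let $Z'$ be an irreducible variety with $p_g(Z')>0$, on which a finite index subgroup of $\Gamma$ acts birationally. Then there is no equivariant rational map $f\colon Z'\dra\Pi/G'$ dominating $B$.
\end{lmm}
\begin{proof}
First we show that no proper closed subvariety $W\subset\Pi/G'$ dominating $B$ is invariant under a finite index subgroup. The fibers of $W\to B$ would define a rational map from $\Pi$ to the Chow variety of an equivariant compactification of $G/G'$. This map is $G$-equivariant and $\Gamma$-invariant. Invariant rational functions on $B$ are constant, so by Rosenlicht's theorem the image is generically a single $G$-orbit. We obtain an invariant reduction to the stabilizer of a proper subvariety of $G/G'$, contradicting Lemma~\ref{hull}.

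In particular $f$ is dominant. Let $d$ be its relative dimension. Replace $f$ by a projective model which is smooth over a dense open subset of $\Pi/G'$. Let $\mathbb V\subset R^df_*\QQ$ be the smallest subvariation of Hodge structure containing the $(d,0)$-part. It is a birational invariant of $f$. Hence the union of the divisors in $\Pi/G'$ around which $\mathbb V$ has non trivial monodromy is invariant, and none of them dominates $B$. Thus $\mathbb V$ extends as a local system to the whole general fiber $G/G'$.

The fibers $G/G'$ are covered by affine lines, namely orbits of one-parameter unipotent subgroups. The restriction of $\mathbb V$ to a general such line is constant. Let $F\to\PP^1$ be a smooth projective model of the preimage of the line. By the Leray spectral sequence and~\cite{Zu}, $H^{d+1,0}(F)$ embeds in $H^1(\PP^1,\mathbb V_\CC)=0$. But the components of these $F$ form a covering family of $Z'$, and a general member of a covering family of a variety with $p_g>0$ has $p_g>0$. This is a contradiction.
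\end{proof}

\subsection{Proof of Proposition~\ref{hom}}
For $m\ge3$ we refine $\Pi$ to a principal $G_m$-bundle $\Pi_m$, where $G_m$ is a linear algebraic group acting on a projective scheme $Y_m$. Let $\gm\subset R$ be the maximal ideal.
\begin{itemize}
\item In case (1), $Y_m=\PP^1_{R/\gm^m}$. A point of $\Pi_m$ over $y$ is an $m$-jet of symplectic chart at $y$, together in case (1a) with a trivialization of $D$ over $\Spec R/\gm^m$.
\item In case (2), $\Pi_m=G_m=\Aut(mC)$ and $Y_m=T\times_S(m-2)C$.
\end{itemize}
A point of $Z\times_B\Pi_m$ determines, by restriction, a vector bundle on $Y_m$. Its isomorphism class is constant along $\Gamma$-orbits.

We claim that for very general $z\in Z$ the stabilizer in $G_m$ of this isomorphism class surjects onto $G$. Call two points of $Z$ equivalent if they give the same bundle on $Y_m$ up to isomorphism and the action of $G_m$. This relation is constructible, so on a dense open set its classes are the fibers of a $\Gamma$-invariant rational map. Let $Z'$ be an irreducible component of a very general fiber. Then $p_g(Z')>0$, and $Z'$ is invariant under a finite index subgroup. It dominates $B$, because in case (1) there are no invariant curves and a very general point of $B$ has infinite orbit.

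Fix one of the bundles on $Y_m$ arising from $Z'$, and let $G'\subset G$ be the image of its stabilizer. The points of $Z'\times_B\Pi_m$ which give that bundle define an equivariant rational map $Z'\dra\Pi/G'$. By Lemma~\ref{furst} we have $G'=G$, as claimed.

Now fix a very general $z$, and compatible points of the $\Pi_m$ over it. Let $\cV_m$ be the resulting bundles. Let $A_m$ be the linear algebraic group of pairs consisting of $\varphi\in G_m$ and an isomorphism $\varphi^*\cV_m\cong\cV_m$. The images of $A_{m'}\to A_m$ stabilize as $m'\to\infty$. The stable images form an inverse system of surjections, and they surject onto $G$. Hence every element of $G$ lifts to $\varprojlim A_m$. By Levi's theorem, so does every homomorphism $\SL_2\to G$.

In case (1a) we lift $\SL_2\to\{1\}\times\PGL_2$. In case (1b) we lift the Levi subgroup and a non zero element of $\Sym^3\CC^2$. By conjugacy of Levi subgroups, a change of coordinates puts the action of $\SL_2$ in the stated form. In case (2) we lift $\SL_2\to\Aut(C)$. The resulting action on $\widehat S$ descends to the node obtained by contracting $C$. It then lifts to the double cover of the node, a formal plane, where it can be linearized. \qed

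\section{A Grauert--M\"ulich theorem}\label{sec:GM}

\subsection{Main results}
Put
\[
g:=r^2+3r.
\]
\begin{thm}\label{GM}
Let $N$ have rank one. Let $\cF$ be admissible on a very general $N$-fourfold $X$, and let $\cK$ be an irreducible component of $\Def(X,\cF,N)$. Then the splitting type of a general member of $\cK$ on a general fiber of $p$ has all gaps smaller than $g$.
\end{thm}

\begin{crl}\label{transfer}
Let $\cF$ be admissible on $X=X(S,C)$, where $\Pic(S)=\ZZ[C]$. For general $y\in S$, the splitting type of $\cF$ on $\ell_y$ has all gaps smaller than $g$.
\end{crl}

We say that $\cF$ \emph{jumps} at $y\in B$ if its splitting type on $\ell_y$ is not the one on a general fiber. If $\Pic(B)=0$ there are finitely many such points.

\subsection{Fixed jumping fibers}
Let $N$ have rank one and let $X$ be a very general $N$-fourfold. The space $M(X,\omega)$ does not depend on $\omega$. Let $J(X)\subset B$ be the set of points $y$ such that the general member of some irreducible component of $M(X,\omega)$ jumps at $y$. It is finite by Proposition~\ref{verb}(1).

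\begin{lmm}\label{fixed}
The set $J(X)$ is empty.
\end{lmm}
\begin{proof}
Cover all pairs consisting of an $N$-fourfold with $\NS=N$ and an admissible bundle by countably many Kuranishi families, on which the jumping loci are finite. Stratify their bases by manifolds such that, on each stratum:
\begin{itemize}
\item the general splitting type is constant, and the map to $\Omega_N$ has constant rank;
\item the jumping locus is a union of sections, each of constant rank along the fibers of the map to $\Omega_N$.
\end{itemize}
Since $X$ is very general, only strata which are submersive over $\Omega_N$ lie over it. Hence the points of $J(X)$ extend to disjoint holomorphic sections $y_1,\dots,y_n$ of the family $\cB\to U$ of base surfaces, over a neighborhood $U\subset\Def(X,N)$. They satisfy $y_i(t)\in J(X_t)$ for very general $t$.

Thus $|J|$ is lower semicontinuous on very general periods. It is also $\Mon_N$-invariant, and the orbits are dense. So it is constant, and $J(X_t)=\{y_1(t),\dots,y_n(t)\}$ for very general $t\in U$.

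The family $\cB\to U$ is everywhere a Kuranishi family of $K3$ surfaces. By density there is $w\in U$ such that $B_w$ is a very general surface of degree $(2,2,2)$ in $(\PP^1)^3$. A finite index subgroup of $\Aut(B_w)$ acts on $H^2(B_w;\QQ)=N^\perp_\QQ$ through $\Mon_N$. Let $\varphi$ belong to it. Then $\varphi$ acts on the germ of $\cB\to U$ at $w$. For very general $t$, Torelli gives an isomorphism $X_t\cong X_{\varphi(t)}$. The induced isomorphism $B_t\cong B_{\varphi(t)}$ is the one given by $\varphi$, because the two agree on cohomology. Hence $\varphi$ maps $J(X_t)$ to $J(X_{\varphi(t)})$, and by continuity it permutes the points $y_i(w)$.

Cantat and Dujardin~\cite[Thm.~A]{CD} proved that the automorphism group of a very general $(2,2,2)$ surface has no finite orbit. Therefore $n=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{GM}}
Suppose that the general splitting type satisfies $e_s-e_{s+1}\ge g$. Replace $(X,\cF)$ by a very general point of $\cK$. Near it $\cK$ is smooth, is submersive over $\Def(X,N)$, and coincides with $\Def(X,\cF,N)$. Let $\cF^+\subset\cF_{|D}$ be the saturated subsheaf whose restriction to a general fiber is $\bigoplus_{i\le s}\cO(e_i)$.

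\smallskip
\emph{Step 1: $\cF^+$ is a subbundle.} Call $y\in B$ \emph{irregular} if $\cF^+$ is not a subbundle along $\ell_y$. Irregular points are jumping points. Suppose that one exists. Since our point of $\cK$ is very general, the irregular point extends to a holomorphic family of irregular points over a neighborhood in $\cK$. By Lemma~\ref{fixed}, this family is non constant along the fibers of $\cK\to\Def(X,N)$.

Choose a nearby special $X_t$. The fiber $\cK_t$ is open in a component $M$ of $M(X_t,H)$. The graph of the family over $\cK_t$ lies in an irreducible component $Z$ of the closure of the irregular locus in $M\times B_t$. This $Z$ is generically finite over $M$, and invariant under a finite index subgroup of $\Gamma$. Its image in $B_t$ has positive dimension. There are no invariant curves, so $Z$ dominates $B_t$.

Thus Proposition~\ref{hom}(1) applies at a very general point of $Z$. By Lemma~\ref{local} that point is not irregular, which is a contradiction.

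\smallskip
\emph{Step 2: $\cF^+$ extends to first order.} Let $\cF$ be $\omega$-stable. Let $X'\to\Spec\CC[\epsilon]/(\epsilon^2)$ be the first order twistor deformation defined by $\omega$. The bundle $\cF$ extends to $X'$. Let $\cI$ be the ideal of $D$ in $X'$, and let $D'$ be the subscheme defined by $\cI^2$. We have
\begin{equation}\label{conormal}
0\longrightarrow\cO_D\overset{\epsilon}{\longrightarrow}\cI/\cI^2\longrightarrow\cO_D(-D)\longrightarrow0.
\end{equation}
Put $\cF^-=\cF_{|D}/\cF^+$. Let $\cH$ be $Hom(\cF^+,\cF^-)$ or its twist by $\cO_D(-D)$. It has rank at most $r^2/4$, and on non jumping fibers all its degrees are at most $2-g$.

Locally on $B$, the sheaf $R^1p_*\cH$ is the cokernel of a map of vector bundles which is injective on fibers outside a finite set. So it has projective dimension at most one, and it has no sections with finite support. Lemmas~\ref{multi}(1) and~\ref{wronski} now give $H^0(R^1p_*\cH)=0$. Since $p_*\cH=0$, we get $H^1(D,\cH)=0$. Hence
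\[
H^1(D,Hom(\cF^+,\cF^-)\otimes\cI/\cI^2)=0,
\]
and $\cF^+$ extends to a vector bundle on $D'$.

\smallskip
\emph{Step 3: the obstruction.} The group $\Pic(D)$ is infinite cyclic, and $\det\cF^+$ has positive degree on the fibers because $c_1(\cF)=0$. By Step~2, $\cO_D(nD)$ extends to $D'$ for some $n\ne0$.

The obstruction to such an extension is the image of the obstruction to extending $\cO_X(nD)$ to $X'$, under the maps
\[
H^2(X,\cO_X)\longrightarrow H^2(D,\cO_D)\overset{\epsilon}{\longrightarrow}H^2(D,\cI/\cI^2).
\]
The obstruction on $X$ is non zero because $q(D,\omega)\ne0$. The first map is injective. We reach a contradiction by showing that the second map is injective too.

On a fiber $\ell$, the class of~\eqref{conormal} in $H^1(\ell,\cO(D))\cong H^1(\Omega^1_\ell)$ is a non zero multiple of $\int_\ell\omega$. Hence $(\cI/\cI^2)_{|\ell}\cong\cO(1)\otimes W$ with $\dim W=2$. The nowhere zero section $\epsilon$ identifies $H^0(\cO(1))$ with $W^\vee$. It therefore identifies $H^0(\ell,\cI/\cI^2)$ with $\End(W)$, in such a way that $\epsilon$ becomes the identity. Half the trace gives a canonical splitting of $\cO_B\to p_*(\cI/\cI^2)$. The higher direct images of $\cO_D$ and $\cI/\cI^2$ vanish, so the second map is injective. \qed

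\subsection{Proof of Corollary~\ref{transfer}}
Suppose that $e_s-e_{s+1}\ge g$. The splitting type is constant on an open set $S^\circ$, the complement of $C$ and of a finite set. Over $S^\circ$ we have bundles $\cF^\pm$ as above. By Lemmas~\ref{multi}(2) and~\ref{wronski},
\[
H^1(\PP(\Theta_{S^\circ}),Hom(\cF^+,\cF^-))=0.
\]
Let $\cK$ be an irreducible component of the germ $\Def(X,\cF,\la\delta\ra)$. The curves $\ell_y$, for $y\in S^\circ$, deform in a smooth family over $\Def(X,\la\delta\ra)$, because away from the flopped plane this is a family of Hilbert squares. By the vanishing above, $\cF^+$ extends as a subbundle over every infinitesimal neighborhood of the base point of $\cK$. By semicontinuity of the degrees of the subbundle and of the quotient, the general splitting type over $\cK$ has a gap of size at least $g$. This contradicts Theorem~\ref{GM} at a very general point of $\cK$. \qed

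\section{Proof of Theorem~\ref{main} and Corollary~\ref{finite}}\label{sec:proof}

\subsection{The bound for admissible bundles}
\begin{prp}\label{adm}
If an admissible bundle exists on some fourfold, then $k\le 3r^7$.
\end{prp}
\begin{proof}
Put $b:=(r-1)g$. A splitting type of degree zero whose gaps are smaller than $g$ is $b$-bounded.

\smallskip
\emph{Step 1: choice of the fourfold.} By Proposition~\ref{verb}(1) there is an admissible bundle $\cF$ on a very general $\la\gamma\ra$-fourfold $X$. Write $D_\gamma$ for its exceptional divisor. By Theorem~\ref{GM}, after a small deformation we have:
\begin{enumerate}
\item[(i)] $\cF$ is $b$-bounded on all but finitely many fibers of the $\PP^1$-bundle $D_\gamma$.
\end{enumerate}
This is an open condition on $\Def(X,\cF,\la\gamma\ra)$. By density and Proposition~\ref{verb}(2) we may deform further, and change the marking, so that $X$ is a very general $\la\delta,\gamma\ra$-fourfold. The unique divisor of class $\gamma$ on $S^{[2]}$ is singular along $C^{(2)}$, while $D_\gamma$ is smooth. So $X=X(S,C)$ by Proposition~\ref{struct}(2). Corollary~\ref{transfer} gives:
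\begin{enumerate}
\item[(ii)] $\cF$ is $b$-bounded on $\ell_y$ for all but finitely many $y\in S\setminus C$.
\end{enumerate}
This is an open condition on $\Def(X,\cF,\la\delta,\gamma\ra)$. Indeed, a curve on a nearby $K3$ surface which specializes into $C$ has class a multiple of $\gamma$, so it is the deformation of $C$.

By Proposition~\ref{special} we may therefore assume that $X=X(S,C)$ is special, that $\cF$ is very general in a component of $M(X,H)$, and that (i) and (ii) hold. We identify $\widehat S$ as in Proposition~\ref{hom}(2).

\smallskip
\emph{Step 2: the curves $m_c$.} The classes $(\delta,\gamma)$ have degrees $(-1,0)$ on $\ell_y$ and $(1,-2)$ on a line of $C^{(2)}$. Hence they have degrees $(-1,2)$ on $n_c$ and $(0,-2)$ on $m_c$. The classes orthogonal to both have degree zero on all these curves. It follows that $\nu(m_c)\subset D_\gamma$, and that $\nu$ maps $m_c$ isomorphically onto a fiber of $D_\gamma$. By (i) and $\SL_2$-equivariance, $\nu^*\cF$ is $b$-bounded on every $m_c$.

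\smallskip
\emph{Step 3: the curves $n_c$.} Use the coordinates $x=y_2/y_1$ and $s=y_1^2$ on the resolution of $\CC^2/\pm1$. The formal curve $\Spec\CC[[s]]$ given by $x=0$ is transverse to $C$ at a point $c$. It is preserved by the upper triangular group, and fixed pointwise by its unipotent radical. Let $\Sigma$ be the pull-back of $T$ to this curve, and let $\cV$ be the pull-back of $\cF$ to $\Sigma$.

A tangent direction $[\dot x:\dot s]$ along $x=0$ has linear coordinates
\[
[\dot y_1:\dot y_2]=[\dot s:2s\dot x].
\]
The only indeterminacy point is $s=\dot s=0$, which is the point of $K$. So we get an equivariant morphism $\pi\colon\Sigma\to\PP^1_{\CC[[s]]}$. It contracts the $(-1)$-curve $m_c$, and maps $n_c$ isomorphically onto the closed fiber.

The bundle $\overline\cV=(\pi_*\cV)^{\vee\vee}$ is equivariant, and by (ii) it is $b$-bounded on the generic fiber. By Lemma~\ref{levelt} it is $(b+r-1)$-bounded on the closed fiber. By Step~2 the restriction of $\cV(jm_c)$ to $m_c$ has no sections for $j>b$. Hence $\pi^*\overline\cV\subset\cV(bm_c)$. Restricting to $n_c$, we find that all degrees of $\cV_{|n_c}$ are at least $-b'$, where
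\[
b':=2b+r-1\le4r^3.
\]
The same argument applies to $\cF^\vee$. Thus $\cF$ is $b'$-bounded on a line of the plane $P$, hence on a general line.

\smallskip
\emph{Step 4: conclusion.} The Harder--Narasimhan factors of $\cF_{|P}$ have ranks $r_i$ and slopes $\mu_i$ with $|\mu_i|\le b'$. The normal bundle of $P$ is $\Omega^1_P$, so $\int_Pc_2(X)=-3$. Bogomolov's inequality for the factors gives
\[
3k=\int_P\mathrm{ch}_2(\cF)\le\frac12\sum_i r_i\mu_i^2\le\frac r2(b')^2\le8r^7. \qedhere
\]
\end{proof}

\subsection{End of the proofs}\label{sub:end}
\begin{proof}[Proof of Theorem~\ref{main}]
By openness we may assume that $\cE$ is stable for a very general K\"ahler class $\omega$. Then $End(\cE)$ is polystable and hyperholomorphic. Write $End(\cE)=\bigoplus\cF_i$, with $\cF_i$ stable and hyperholomorphic of rank $r_i$.

The class $c_1(\cF_i)$ is orthogonal to $\omega$, hence zero. View $c_2(\cF_i)\in\Sym^2H^2(X;\QQ)$ as an endomorphism of $H^2(X)$. It commutes with $\mathrm{SU}(2)$, so it is scalar on the span of $\omega$, the symplectic form and its conjugate. It is rational and $\omega$ is very general, so it is scalar on $H^2(X)$. Thus $c_2(\cF_i)=k_ic_2(X)$.

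Proposition~\ref{adm} gives $k_i\le3r_i^7$, the case $r_i=1$ being trivial. Since $\sum r_i=r^2$, we get $k=\sum k_i\le3r^{14}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
The class $\Delta(\cE)$ is integral, so by Theorem~\ref{main} it takes finitely many values. In (1), after twisting, $c_1(\cE)$ also takes finitely many values, and we conclude by~\cite{Mar}. In (2), $\Pic(X)=0$ and the rational Hodge classes in $H^4(X)$ are the multiples of $c_2(X)$. Hence every stable bundle of rank $r\ge2$ is admissible for one of finitely many $k$, and we conclude by Proposition~\ref{verb}(1).
\end{proof}

\appendix
\section{Equivariant bundles on families of lines}

\subsection{Jumps of the splitting type}
Let $\mathsf B\subset\SL_2$ be the upper triangular group. We normalize the weights of its diagonal torus so that the Lie algebra of the unipotent radical has weight $2$.

\begin{lmm}\label{levelt}
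Let $\mathsf B$ act in the standard way on $\PP^1$, and through the torus on $\CC[[s]]$, with $s$ of weight at most zero. Let $\cV$ be an equivariant vector bundle of rank $r$ on $\PP^1_{\CC[[s]]}$. Then its splitting types on the closed and generic fibers differ by at most $r-1$ in each entry.
\end{lmm}
\begin{proof}
Let $\partial$ generate the Lie algebra of the unipotent radical. Choose an affine coordinate $z$ with $\partial=d/dz$, and let $\infty$ denote the fixed section.

The operator $\partial$ acts linearly on the free $\CC[[s]]$-module $H^0(\cV(n\infty))$. The non leading coefficients of its characteristic polynomial have positive weight, so they vanish. Thus $\partial$ is locally nilpotent on the module of sections of $\cV$ away from $\infty$. That module is therefore $W[z]$, where $W=\ker\partial$ is free of rank $r$.

Let $\vartheta=z\partial$, and let $\cV'$ be the reflexive hull of $\sum_{i<r}\vartheta^i\cV$. It is locally free. Since $\partial$ preserves $\cV$, we have
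\begin{equation}\label{sandwich}
\cV\subset\cV'\subset\cV((r-1)\infty).
\end{equation}
For a regular singular connection of rank $r$, the saturation of a lattice under $\vartheta$ stabilizes after $r-1$ steps (G\'erard--Levelt~\cite{GL}). Our connection is trivial, hence regular singular. So $\cV'$ is $\vartheta$-stable at the generic point of $\infty$, and thus everywhere.

Let $W_n=W\cap H^0(\cV'(n\infty))$. Decomposing into eigenspaces of $\vartheta$ gives
\[
H^0(\cV'(n\infty))=\bigoplus_{i\ge0}z^iW_{n-i}.
\]
Membership in $W_n$ is tested at the generic point of $\infty$, so $W_n$ is a direct summand of $W$. A basis adapted to this filtration splits $\cV'$ as a sum of line bundles. Hence $\cV'$ has the same splitting type on both fibers, and the lemma follows from~\eqref{sandwich}.
\end{proof}

\subsection{Large gaps give subbundles}
\begin{lmm}\label{local}
Let $\cV$ be a vector bundle of rank $r$ on $\PP^1_R$ satisfying the conclusion of Proposition~\ref{hom}(1a) or (1b). Suppose that its splitting type is constant away from the closed fiber, with $e_s-e_{s+1}\ge r^2+3r$. Then the saturated subsheaf $\cV^+\subset\cV$ with generic fiber $\bigoplus_{i\le s}\cO(e_i)$ is a subbundle.
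\end{lmm}
\begin{proof}
Let $d=e_1+\dots+e_s$. The $R$-module $H^0(\bigwedge^s\cV(-d))$ is free of rank one, so it has an $\SL_2$-invariant generator $\sigma$. This is the Pl\"ucker vector of $\cV^+$, and we must show that it vanishes nowhere. Its zero ideal $\mathfrak a$ depends only on the isomorphism class of $\cV$.

Apply Lemma~\ref{levelt} over the line $y_2=0$. It shows that the restriction $\cV_0$ of $\cV$ to the closed fiber has a gap of at least $r^2+r+2$ in position $s$. Let $\cQ_0\subset\cV_0$ be the corresponding subbundle of rank $s$. The same lemma and semicontinuity give
\[
0\le j:=\deg\cQ_0-d\le r(r-1)/2.
\]
The gap exceeds $j$, so
\begin{equation}\label{sections}
H^0\bigl((\textstyle\bigwedge^s\cV_0/\det\cQ_0)(-d)\bigr)=0,\qquad H^0(\textstyle\bigwedge^s\cV_0(-d))=H^0(\cO(j)).
\end{equation}
The leading term of $\sigma$ is a non zero invariant element of $H^0(\cO(j))\otimes\gm^i/\gm^{i+1}$ for some $i$.

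Every homogeneous bundle on $\PP^1$ is a sum of bundles $\Sym^m\CC^2\otimes\cO(e)$. By Clebsch--Gordan, all irreducible constituents of $H^1(Hom(\cQ_0,\cV_0/\cQ_0))$ have highest weight at least $n:=r^2+2$. Extensions of $\cQ_0$ to infinitesimal neighborhoods are unique, so the obstructions to extending it are invariant.

In case (1a) the obstructions therefore vanish to all orders. The resulting subbundle is $\cV^+$, by semicontinuity, and we are done.

In case (1b), $\cQ_0$ extends to a subbundle $\cQ$ modulo $\gm^n$. By~\eqref{sections}, $\sigma$ is a section of $\det\cQ(-d)\cong\cO(j)$ modulo $\gm^n$. Let $z=[z_1:z_2]$ be the coordinates on $\PP^1$, and put $u=z\wedge y$. The invariants in $H^0(\cO(j))\otimes R$ are the multiples of $u^j$. Hence $i=j$ and
\[
\mathfrak a+\gm^n=(u^j)+\gm^n.
\]
If $j=0$ we are done.

Suppose that $j>0$. Write $\varphi(y)=y+v(y)+\cdots$, with $v$ quadratic. Then $\varphi$ acts on $\PP^1_R$ by $(y,z)\mapsto(\varphi(y),d\varphi_y(z))$, so
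\[
\varphi^*u\equiv u+w\pmod{\gm^3},\qquad w=z\wedge v(y)+dv_y(z)\wedge y.
\]
Since $\varphi$ preserves $\mathfrak a$ and $j+1<n$, the term $ju^{j-1}w$ of $\varphi^*u^j$ is divisible by $u^j$. Thus $w$ vanishes for $z=y$, which says that $y\wedge v(y)=0$. But $v$ is the Hamiltonian field of a non zero cubic form, and $y\wedge v(y)$ is $\pm3$ times that form. This is a contradiction.
\end{proof}

\end{document}
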